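\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper, margin=1.3in]{geometry}
\usepackage[unicode]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Cayley and coassociative torus fibrations: Instability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
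We show that fibrations by Cayley or coassociative four-tori are unstable under torsion-free perturbations. Near a nodal fibre, a non-degenerate perturbation leaves an open set which meets no calibrated torus in the fibre class. We exhibit this on a compact twisted connected sum with holonomy $G_2$, where it rules out the coassociative torus fibration suggested by mirror symmetry.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Manifolds with holonomy $\Spin(7)$ or $G_2$ contain distinguished minimal four-folds, the Cayley and the coassociative submanifolds of Harvey and Lawson \cite{HL}. One would like to understand compact examples by fibering them with such submanifolds. Singular fibres are unavoidable, by work of Baraglia \cite{Bar} in the $G_2$ case and of Lin, Majewski and Rzemieniecki \cite{LMR} in the $\Spin(7)$ case. The usual strategy, proposed by Kovalev \cite{Kov05}, is to start from a holomorphic fibration and to follow it while the ambient structure is perturbed. Englebert developed the deformation theory of conically singular Cayleys for this purpose \cite{EngI}. He then proved stability for a class of fibrations with isolated conical singularities, and applied it to K3 fibrations of twisted connected sums \cite{EngIII}.

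The other natural fibre is the four-torus, and it is the one relevant to mirror symmetry. Following Strominger, Yau and Zaslow \cite{SYZ}, torus fibrations of manifolds with exceptional holonomy were proposed by Acharya \cite{Ach}, Gukov, Yau and Zaslow \cite{GYZ}, and Lee and Leung \cite{LL}. Braun and Del Zotto \cite{BDZ} gave a heuristic construction of a coassociative torus fibration on twisted connected sums. In the neck it is the product of an elliptic fibration of a K3 surface with a two-torus. The discriminant of a coassociative fibration has been expected to have codimension two \cite{Bar}. In the special Lagrangian case Joyce \cite{Joy03} argued that it generically thickens to codimension one. In both pictures the smooth tori fill a dense set.

In this paper we prove that this fails for exceptional holonomy. By a \textbf{torus} we mean a compact connected immersed four-fold with the real cohomology ring of $T^4$. Let $X$ be a Ricci-flat elliptic K3 surface with a nodal fibre, near whose node the fibration is $y=x_1x_2$. Let $T$ be a flat two-torus with complex coordinate $z$. The product $X\times T\times\C_w$ has a Cayley form $\Phi_0$, for which the fibres of $(y,w)$ are Cayley. To a first order deformation $\dot\Phi$ we associate a map $s_0:T\to\C$ by solving two linear equations (Definition \ref{dfn:split}).

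\begin{thm}[Instability]\label{thm:A}
Let $\Phi_n=\Phi_0+\eta_n\dot\Phi+o(\eta_n)$, with $\eta_n\to0$, be torsion-free $\Spin(7)$-structures on $X\times T\times\{|w|<R_0\}$, and let $K$ be a compact subset. Suppose that $\dd s_0$ is invertible at some $z_0\in T$. Then there is $c>0$ such that for large $n$ no $\Phi_n$-Cayley torus in $K$ which is homologous to a fibre meets the open set
\begin{equation}\label{eq:U}
U(\eta_n,c)=\Big\{|x_1|,|x_2|<\eta_n^{1/10},\quad |y|<\frac{c\,\eta_n}{\log(1/\eta_n)},\quad |z-z_0|<c,\quad |w|<c\Big\}.
\end{equation}
\end{thm}

We then show that perturbations of this kind occur on compact manifolds.

\begin{thm}[Compact examples]\label{thm:B}
There is a compact twisted connected sum $M$, with $G_2$-structures $\varphi_\ell$ of holonomy $G_2$ and neck length $2\ell$, which has the following properties. The neck converges to $X\times T\times\R$, which is fibred by coassociatives with generic fibre $T^4$. Let $F\in H_4(M)$ be the class of a fibre.
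\begin{itemize}
\item[i)] Every compact family of smooth fibres deforms, for large $\ell$, to a family of disjoint $\varphi_\ell$-coassociative tori.
\item[ii)] For all large $\ell$, a non-empty open subset of the middle of the neck meets no coassociative torus of class $F$. This remains true for all torsion-free $G_2$-structures close to $\varphi_\ell$, and for Cayley tori of class $F$ in $M\times S^1$.
\end{itemize}
In particular, neither $M$ nor $M\times S^1$ has a calibrated fibration of class $F$ whose torus fibres are dense, whatever singular fibres are allowed.
\end{thm}

To our knowledge these are the first results in which a small torsion-free perturbation is shown to destroy a Cayley or coassociative fibration over an open set.

The mechanism is as follows. The singular fibre is an immersed $S^2\times T$ whose two sheets cross along $T$. The perturbation pulls the sheets apart by $\eta\,m(z)$ for some function $m$. A nearby torus must join them by a neck $x_1x_2=y(z)$. As for the catenoidal necks in doubling constructions \cite{KY}, this neck carries a flux of size $\eta m/\log(1/\eta)$. The Cayley equation turns the flux into $\bar\partial y$, so $y$ is approximately a translate of a multiple of $s_0$. A non-degenerate zero of $y$ would then kill the vanishing cycle in homology, which cannot happen on a torus. We must treat every torus in the fibre class, and the singularities are not isolated. We therefore use integral estimates for minimal submanifolds in place of deformation theory.

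The results have limits. The missed set is small, so they do not contradict weak forms of the SYZ conjecture in the sense of \cite{Li}. Theorem \ref{thm:A} allows any size of $X$ and $T$, but in Theorem \ref{thm:B} the K3 surface is small compared with $T$. We thus do not treat compact manifolds collapsing to a three-dimensional base; see Remark \ref{rem:collapse}.

\subsubsection*{Notation}
We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$ for a constant independent of $n$. On a submanifold, $\nabla$ and $\Delta=\operatorname{div}\nabla$ refer to the induced metric. Convergence of ambient structures is smooth convergence on compact sets.

\section{Preliminaries}

\subsection{Cayley planes}

On $\C^4$ with its standard $\mathrm{SU}(4)$-structure, $\Phi_0=\frac12\omega^2+\re\Omega$ is a Cayley form. The Cayley planes form a compact submanifold of codimension four in the Grassmannian, and it contains the complex planes \cite{HL}. We write $\Theta(\Pi)$ for the distance from an oriented four-plane $\Pi$ to the complex planes.

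\begin{lem}\label{lem:angle}
Let $w$ be a unitary coordinate. If $|\Phi-\Phi_0|\lesssim\eta$ and $\Pi$ is $\Phi$-Cayley, then $\Theta(\Pi)\lesssim|\dd w|_\Pi|+\eta$.
\end{lem}
\begin{proof}
Moving $\Pi$ by $O(\eta)$, we may assume that $\Phi=\Phi_0$. If $e=|\dd w|_\Pi|$ is small, the $w$-axis is within $O(e)$ of a two-plane in $\Pi^\perp$. As $\Spin(7)$ is transitive on two-planes, an element within $O(e)$ of the identity takes $\Pi$ into $\{w=0\}$. There $\Phi_0=\frac12\omega^2$, so the image is complex by Wirtinger's inequality.
\end{proof}

\begin{lem}\label{lem:linear}
Let $(x,u,z,w)$ be complex linear coordinates, with $z,w$ unitary and orthogonal to the $(x,u)$-plane. Write planes near $\{u=w=0\}$ as graphs over $(x,z)$. Then the Cayley condition expresses $\bar\partial u$ as a smooth function of $(\partial u,\partial w,\bar\partial w)$ which vanishes when $\bar\partial w=0$. Its linear part is
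\[
\partial_{\bar z}u=\kappa\,\partial_x\bar w,\qquad \partial_{\bar x}u=\kappa'\,\partial_z\bar w,\qquad \kappa,\kappa'\ne0 .
\]
\end{lem}
\begin{proof}
A substitution $(x,u)\mapsto(a x+bu,a'u)$ only changes $\kappa$ and $\kappa'$. So we may assume that the coordinates are unitary and $\Omega=\dd x\wedge\dd u\wedge\dd z\wedge\dd w$. On the graph, the density of $\vol-\Phi_0$ is $2|\partial_{\bar z}u-\partial_x\bar w|^2+2|\partial_{\bar x}u+\partial_z\bar w|^2$ up to higher order terms. This identifies the tangent space of the Cayley Grassmannian. The function vanishes when $\bar\partial w=0$ because complex planes are Cayley.
\end{proof}

\subsection{Analysis on minimal submanifolds}

Let $N$ be a closed immersed minimal four-fold of bounded volume in a manifold of bounded geometry. Let $B_t$ be the ambient ball of radius $t\le1$ about $p\in N$, and $d$ the distance from $p$. Intersections and integrals are taken on the domain of the immersion. For a Lipschitz function $u\ge0$, the monotonicity formula \cite[\S17--18]{Sim} gives
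\[
\frac{\dd}{\dd t}\Big(e^{Ct}t^{-4}\int_{N\cap B_t}u\Big)\ge e^{Ct}t^{-5}\int_{N\cap B_t}\langle d\nabla d,\nabla u\rangle .
\]
Integrating this inequality yields the following three estimates. In the last one we assume that $\Delta u\ge-f$ weakly, where $f\ge0$.
\begin{gather}
t^4\lesssim\vol(N\cap B_t)\lesssim t^4,\label{eq:vol}\\
t^{-4}\int_{N\cap B_t}u\lesssim\int_Nu+\int_N\frac{|\nabla u|}{\max(d,t)^3},\label{eq:riesz}\\
u(p)\lesssim R^{-4}\int_{N\cap B_R}u+\int_0^Rt^{-3}\Big(\int_{N\cap B_t}f\Big)\dd t.\label{eq:mean}
\end{gather}
We also use two standard results from \cite{Sim}. Calibrated submanifolds of locally bounded volume, for converging calibrations, subconverge to a calibrated integral cycle. The convergence holds as currents, as varifolds and locally in the Hausdorff sense. By Allard's theorem it is smooth and graphical wherever the limit is smooth with multiplicity one.

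\subsection{Perturbations of a nodal fibre}\label{sec:model}

Let $X$ be a K3 surface with a Ricci-flat K\"ahler metric and an elliptic fibration $\pi:X\to\PP^1$. Let $C$ be a fibre of type $I_1$, that is, an irreducible rational curve with one node. Let $y$ be a coordinate on $\PP^1$ vanishing at $\pi(C)$. Choose holomorphic coordinates at the node with $y=x_1x_2$. We put $r=\max(|x_1|,|x_2|)$ and fix $r_*>0$ so that these coordinates are defined for $r\le2r_*$. The normalisation $\tilde C\cong\PP^1$ has two points $p_1,p_2$ over the node. They lie on the \textbf{branches} $\{x_2=0\}$ and $\{x_1=0\}$, and $x_j$ is a coordinate at $p_j$.

Give $W=X\times T\times\C$ a product Calabi--Yau structure $(g_0,\omega,\Omega)$, with unitary coordinates $z,w$ on the last two factors. Put $\Phi_0=\frac12\omega^2+\re\Omega$. The singular fibre $S=C\times T\times\{0\}$ is the image of $\tilde S=\tilde C\times T$, and it crosses itself along a torus $\Sigma\cong T$. We write $F$ for its homology class, $\dd A$ for the area form of $T$, and $\kappa$ for the constant of Lemma \ref{lem:linear} along $\Sigma$, with $(x,u)=(x_1,x_2)$.

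\begin{dfn}\label{dfn:split}
A \textbf{perturbation} is a sequence of torsion-free $\Spin(7)$-structures $\Phi_n$ on $\{|w|<R_0\}$, together with positive numbers $\eta_n\to0$, such that $(\Phi_n-\Phi_0)/\eta_n$ converges. Let $g_n$ be the induced metrics, and put
\[
B=\lim_{n\to\infty}\eta_n^{-1}\Hess_{g_n}w .
\]
Let $h:\tilde S\to\C$ solve $\Delta h=\tr_SB-\text{const}$, where the constant is the mean of $\tr_SB$. Put $h_j=h(p_j,\cdot)$. The \textbf{splitting function} is
\[
m=h_1-h_2:T\longrightarrow\C .
\]
Finally, $s_0:T\to\C$ is the solution with mean zero of $\partial_{\bar z}s_0=\bar m-\text{const}$, where the constant is the mean of $\bar m$.
\end{dfn}

\section{Cayley tori near a nodal fibre}

We fix a perturbation. We drop the index $n$ where possible and write $L=\log(1/\eta)$.

\begin{thm}[Neck equation]\label{thm:neck}
Let $N_n$ be $\Phi_n$-Cayley tori of class $F$, contained in a fixed compact set. Suppose that they contain points $P_n$ with
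\[
r(P_n)\le\eta^{1/10},\qquad y(P_n)=O(\eta/L),\qquad w(P_n)\to0 .
\]
After passing to a subsequence, there is a function $s=\frac\kappa2s_0+\mathrm{const}$ such that:
\begin{itemize}
\item[i)] $(L/\eta)\,y-s(z)\to0$ uniformly on $N_n\cap\{r\le\eta^{1/10}\}$;
\item[ii)] $s$ has winding number zero around every disc in $T$ on whose boundary it does not vanish.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If the theorem fails, then along a subsequence there are tori meeting $U(\eta_n,c_n)$ with $c_n\to0$. Part i) gives $s(z_0)=0$. As $\dd s$ is invertible at $z_0$, the winding number around a small disc is $\pm1$. This contradicts ii).
\end{proof}

The rest of this section proves Theorem \ref{thm:neck}. Translating by $w(P_n)$ does not change the limit of $(\Phi_n-\Phi_0)/\eta_n$, so we assume that $w(P_n)=0$. We pass to subsequences freely, and put $N(R)=N\cap\{r\le R\}$.

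\subsection{The vanishing cycle}

\begin{lem}\label{lem:conv}
The tori $N$ converge to $S$ with multiplicity one.
\end{lem}
\begin{proof}
Their volumes $\int_F\Phi_n$ are bounded, so they converge to a $\Phi_0$-calibrated cycle of class $F$. Since $\int_F\re\Omega=0$, this cycle is calibrated by $\frac12\omega^2$. By King's theorem \cite{King} it is a positive sum of complex surfaces. The closed forms $\omega\wedge\pi^*\omega_{\PP^1}$ and $\omega\wedge i\,\dd w\wedge\dd\bar w$ are non-negative on complex planes and vanish on $F$. Hence $\pi$ and $w$ are constant on each component. The support is connected and meets $\Sigma$, so it is $S$. The homology class fixes the multiplicity.
\end{proof}

Thus $N\setminus N(r_*)$ is a graph, diffeomorphic to the product of $T$ and an annulus. Suppose that $N$ is a graph over the two branches for $R\le r\le r_*$. We call these graphs the \textbf{sheets}. Then $\partial N(R)$ consists of two three-tori $Y_1$ and $Y_2$, and $Y_j$ is fibred over $T$ by circles $|x_j|=R$. All these circles are homologous in $N$ up to sign. We call their class $\nu$ the \textbf{vanishing cycle}.

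\begin{lem}\label{lem:top}
For large $n$ we have $\nu\ne0$ in $H_1(N;\R)$. Consequently:
\begin{itemize}
\item[i)] Every regular fibre of $z:N(R)\to T$ has a component which meets both $Y_1$ and $Y_2$.
\item[ii)] Let $D\subset T$ be a disc, and suppose that $y\ne0$ on the part of $N(R)$ over $\partial D$. Then $y$ has winding number zero along the loop $\{x_2=R,\ z\in\partial D\}\subset Y_2$.
\end{itemize}
\end{lem}
\begin{proof}
Suppose that $N(r_*)$ is disconnected along a subsequence. As $N$ is connected, there are two components, each bounded by one $Y_j$. Each converges to a single branch with multiplicity one, so it is a graph by Allard's theorem. Then $N\cong S^2\times T$, which is not a torus.

Hence $Y_1$ does not separate $N$. Its Poincar\'e dual in $H^1(N;\R)$ is non-zero and restricts to zero on $Y_1$. The classes $\re\dd z$ and $\im\dd z$ are independent on $Y_1$. So these three classes are independent, and their product is non-zero because $N$ is a torus. This product is Poincar\'e dual to a multiple of $\nu$, whence $\nu\ne0$.

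If i) failed, a component of the fibre would be an oriented surface bounded by $\nu$.

For ii), perturb $\partial D$ so that the part of $N(R)$ over it is a three-manifold $Q$. It is bounded by one two-torus in each $Y_j$. Let $\alpha$ be a closed one-form on $N$ with $\alpha(\nu)=1$. The loops $\{x_j=R,\ z\in\partial D\}$ bound discs in $Y_j$, so $\alpha$ has period zero on them. As $x_1\ne0$ on $Q$, Stokes' theorem gives $\int_{\partial Q}\alpha\wedge\dd\arg x_1=0$. The first boundary component contributes zero. On the second we have $x_1=y/x_2$, so it contributes $\pm2\pi$ times the winding number of $y$.
\end{proof}

\subsection{A priori estimates}

We measure the distance from $N$ to $S$ by
\[
\delta=\eta+\sup_N(|w|+|y|),
\]
which tends to zero by Lemma \ref{lem:conv}. Since $N$ is minimal, the Laplacian of an ambient function is the trace over $TN$ of its $g_n$-Hessian. The $g_0$-Hessian of $w$ vanishes, and that of $y$ is trace-free on complex planes. Writing $\Theta=\Theta(TN)$ and using Lemma \ref{lem:angle}, we get
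\begin{equation}\label{eq:lap}
|\Delta w|\lesssim\eta,\qquad\Theta\lesssim|\nabla w|+\eta,\qquad|\Delta y|\lesssim\Theta+\eta .
\end{equation}
The Caccioppoli inequality, applied first to $w$ and then to $y$, gives
\begin{equation}\label{eq:cacc}
\int_{N\cap B_t}\big(|\nabla w|^2+|\nabla y|^2+\Theta^2\big)\lesssim\delta^2t^2 .
\end{equation}
For $\delta\le R\le r_*$ we can cover $N(R)$ by $O(R^{-2})$ balls of radius $R$. Hence
\begin{equation}\label{eq:tube}
\vol N(R)\lesssim R^2,\quad\int_{N(R)}\big(|\nabla w|+|\nabla y|+\Theta\big)\lesssim\delta R,\quad\int_{N(R)}\big(|\nabla w|^2+\Theta^2\big)\lesssim\delta^2 .
\end{equation}
For the part of $N(R)$ over a disc of radius $\sigma\ge R$ in $T$, each bound gains a factor $\sigma^2$.

\begin{lem}[Maximum principle]\label{lem:max}
Let $R\ge\delta$ be small. If $|\Delta u|\lesssim\Theta+\delta/R$ on $N(R)$, then
\[
\sup_{N(R)}|u|\lesssim\sup_{\partial N(R)}|u|+\delta R .
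\]
\end{lem}
\begin{proof}
We may take $u$ real. Extend $v=(u-\sup_{\partial N(R)}|u|)_+$ by zero to $N$. Then $\Delta v\ge-f$, where $f=|\Delta u|$ on $N(R)$ and $f=0$ elsewhere. Let $k$ be a large constant. By \eqref{eq:cacc} we have $\int_{N\cap B_t}f\le C_k\delta t^3$ for $t\le kR$. The support of $v$ meets $B_{kR}$ in volume $O(k^2R^4)$. So \eqref{eq:mean} gives $\sup v\le Ck^{-2}\sup v+C_k'\delta R$. We absorb the first term, and argue in the same way for $-u$.
\end{proof}

\begin{lem}[Graphs]\label{lem:graph}
For $\delta^{1/4}\le r\le r_*$, the torus $N$ is a graph over the two branches. On the $j$-th sheet, regard $w$ and $y$ as functions of $x=x_j$ and $z$. Then
\begin{equation}\label{eq:graph}
|\nabla^kw|+|\nabla^ky|\lesssim\delta r^{-k},\qquad\Delta_Sw=O(\delta),\qquad\bar\partial y=O(\delta),
\end{equation}
where $\Delta_S$ is the Laplacian of the branch. On the first sheet we have moreover
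\begin{equation}\label{eq:CR}
\partial_{\bar z}y=\kappa\,x\,\partial_x\bar w+O(\delta r).
\end{equation}
\end{lem}
\begin{proof}
In this region $N$ lies within $O(\delta/r)=o(r)$ of the branches. Its projection to each branch is proper, and has degree one because this holds at $r=r_*$. Rescale by $1/r$ about any sequence of points in the region. The limit is a calibrated cycle supported in a branch or a plane, and its multiplicity is this degree. So Allard's theorem shows that $N$ is a graph, with small scale-invariant norms.

Put $u=y/x$. The pair $(u,w)$ solves the minimal surface system for $g_n$, and zero solves it for $g_0$. Interior estimates give $|\nabla^ku|\lesssim\delta r^{-k-1}$, and hence the bound on $\nabla^ky$. The bound on $\nabla^kw$ follows from $|w|\le\delta$ and $\Delta w=\tr_{TN}\Hess_{g_n}w$. The metric of the graph differs from that of the branch by $O(\delta/r^2)$ in scale-invariant norms. Hence $\Delta_Sw=\Delta w+O(\delta^2/r^4)=O(\delta)$.

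The Cayley condition depends smoothly on the point and on $\Phi$. By Lemma \ref{lem:linear}, $\bar\partial u$ therefore equals its linear part up to an error
\[
O\big((r+\delta/r^2)\,|\nabla w|+\eta\big)=O(\delta).
\]
Multiplying by $x$ gives the remaining claims.
\end{proof}

\begin{prop}\label{prop:scale}
We have $\delta\lesssim\eta$. For a suitable choice of the additive constant in $h$, we have $w/\eta\to h$ smoothly on compact subsets of $S\setminus\Sigma$.
\end{prop}
\begin{proof}
Let $\lambda=\lim\eta/\delta$. On $S\setminus\Sigma$ the functions $w/\delta$ and $y/\delta$ converge locally smoothly to bounded functions $\hat w$ and $\hat y$, and $\Delta\hat w=\lambda\tr_SB$. Since $\Sigma$ has codimension two, $\hat w$ extends to a solution on $\tilde S$. Hence $\hat w=\lambda h+\text{const}$, and it remains to show that $\lambda>0$.

If $\lambda=0$, then $\hat w$ is constant. By \eqref{eq:lap}, $\Theta/\delta\to0$ locally on $S\setminus\Sigma$. So $\hat y$ is holomorphic and bounded, and thus constant too. Lemma \ref{lem:max} gives
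\[
\sup_N\big(|w/\delta-\hat w|+|y/\delta-\hat y|\big)\lesssim R+o(1)
\]
for each small fixed $R$. Evaluating at $P_n$ shows that $\hat w=\hat y=0$. Hence $\sup_N(|w|+|y|)=o(\delta)$ and $\eta=o(\delta)$, which contradicts the definition of $\delta$.
\end{proof}

From now on we replace $\delta$ by $\eta$ in all estimates. Lemma \ref{lem:graph} applies for $r\ge\eta^{1/5}$.

\subsection{Flux and neck size}

Fix $0<a\le1/10$ and put $\rho=\eta^a$. Constants may depend on $a$ unless we say otherwise. Let $\chi_\sigma$ be a standard mollifier on $T$ at scale $\sigma=\rho^{1/2}$. We write $\av f_j(r,z)$ for the mean of $f$ over the circle $|x_j|=r$ in the $j$-th sheet. The \textbf{flux} of that sheet is
\[
q_j(z)=\rho\,\partial_r\av w_j(\rho,z)=O(\eta).
\]
Put $\vartheta_j=\arg x_j$. Let $\chi\in C^\infty(T)$ be fixed. Let $f$ be a smooth real function on the part of $N(\rho)$ over the support of $\chi$, with $|f|\le\Lambda$. Green's formula, \eqref{eq:lap}, \eqref{eq:tube} and Lemma \ref{lem:graph} give
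\begin{equation}\label{eq:green}
\int_{N(\rho)}\chi\langle\nabla w,\nabla f\rangle=\sum_{j=1}^2\int_{Y_j}\chi f\,\rho\,\partial_rw\;\dd\vartheta_j\,\dd A+O(\Lambda\eta\rho).
\end{equation}
Here we used that the flux through a curve in a surface is conformally invariant.

\begin{lem}[Flux]\label{lem:flux}
We have $|\chi_\sigma*q_j|\lesssim\eta/L$. There is $c\in L^\infty(T)$, independent of $a$, such that with $c_1=c$ and $c_2=-c$ the following hold.
\begin{itemize}
\item[i)] $(L/\eta)q_j\to c_j$ as distributions.
\item[ii)] $\av w_j(\rho,\cdot)/\eta\to h_j-ac_j$ as distributions.
\item[iii)] $|w/\eta-h_j(z)|\le C_0a+o(1)$ on the $j$-th sheet for $\rho\le r\le2\rho$, with $C_0$ independent of $a$.
\end{itemize}
\end{lem}
\begin{proof}
Put $V(r)=\int_T\chi\av w_j\,\dd A$. The metric on a branch has the form $e^{\phi(x)}|\dd x|^2+|\dd z|^2$. Integrating $\Delta_Sw=O(\eta)$ against $\chi$ and averaging over circles gives
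\begin{equation}\label{eq:ode}
|(rV')'|\lesssim\eta\,r\,\|\chi\|_{W^{2,1}}\qquad(\eta^{1/5}\le r\le r_*).
\end{equation}
Let $\chi$ be a translate of $\chi_\sigma$, so that $\|\chi\|_{W^{2,1}}\lesssim1/\rho$. Then $rV'=\int\chi q_j+O(\eta\rho)$ on $[\rho^2,\rho]$. This interval has logarithmic length $aL$, and $V=O(\eta)$. Hence $|\chi_\sigma*q_j|\lesssim\eta/L$.

So $(L/\eta)\chi_\sigma*q_j$ has a weak-$*$ limit $c_j\in L^\infty$. As $q_j=O(\eta)$ and $\sigma L\to0$, this is also the distributional limit of $(L/\eta)q_j$. By \eqref{eq:ode} with a fixed $\chi$, it does not depend on $a$. Taking $f=1$ in \eqref{eq:green} gives $c_1+c_2=0$.

For fixed $\chi$ and $r_0$, \eqref{eq:ode} also gives
\[
V(r_0)-V(\rho)=\log(r_0/\rho)\int\chi q_j+O(\eta r_0^2).
\]
We divide by $\eta$, use Proposition \ref{prop:scale}, and let $r_0\to0$. This proves ii).

Finally, $v=w/\eta-h$ satisfies $|v|+|\Delta_Sv|\lesssim1$ for $\eta^{1/5}\le r\le r_0$, and $v\to0$ on $r=r_0$. As $\Delta_S\log r=0$ and $\Delta_Sr^2\gtrsim1$, the maximum principle gives
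\[
|v|\le CL^{-1}\log(r_0/r)+C(r_0^2-r^2)+o(1).
\]
Since $r_0$ is arbitrary, iii) follows.
\end{proof}

\begin{lem}[Neck size]\label{lem:size}
There is a function $s$, lying in $W^{1,p}(T)$ for all $p<\infty$, such that $(L/\eta)y-s(z)\to0$ uniformly on $N(\rho)$. It is independent of $a$ and satisfies $\partial_{\bar z}s=\frac\kappa2\bar c$.
\end{lem}
\begin{proof}
Put $y_j=\av y_j(\rho,\cdot)$ and $\tilde y=\chi_\sigma*y_1$. We first show that
\begin{equation}\label{eq:yclose}
\sup_{N(\rho)}|y-\tilde y(z)|\lesssim\eta\rho^{1/4}.
\end{equation}
Fix $z$, and consider $y$ on the annulus $\rho^2\le|x_j|\le\rho^{1/2}$. There $y$ and $\partial_{\bar x}y$ are $O(\eta)$. Using the Cauchy transform, we write $y$ as a holomorphic function of size $O(\eta)$ plus an error $O(\eta\rho^{1/2})$. The Laurent expansion then shows that $y=y_j+O(\eta\rho^{1/2})$ on $|x_j|=\rho$.

Next, $y_j$ and $\partial_{\bar z}y_j$ are $O(\eta)$, so $y_j$ is $O(\eta)$ in $C^{0,1/2}(T)$. Hence $y_j=\chi_\sigma*y_j+O(\eta\rho^{1/4})$.

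To compare the two sheets, apply Stokes' theorem on $N(\rho)$ to $\chi(z)\,x_1\dd x_2\wedge\dd z\wedge\dd\bar z$. The exterior derivative has type $(3,1)$, so it is $O(|\chi|\Theta)$ on $N$. The integral of $x_1\dd x_2$ over a circle is $-2\pi i\,y_1$ on the first sheet and $2\pi i\,y_2$ on the second. Taking for $\chi$ a translate of $\chi_\sigma$ and using \eqref{eq:tube}, we get $\chi_\sigma*(y_1-y_2)=O(\eta\rho)$.

This proves \eqref{eq:yclose} on $\partial N(\rho)$. The first two derivatives of $\tilde y$ are $O(\eta/\rho)$, so Lemma \ref{lem:max} extends it to $N(\rho)$.

Averaging \eqref{eq:CR} over circles gives
\[
\partial_{\bar z}\tilde y=\tfrac\kappa2\,\chi_\sigma*\bar q_1+O(\eta\rho)=O(\eta/L).
\]
Since $P_n\in N(\rho)$, \eqref{eq:yclose} shows that $\tilde y=O(\eta/L)$ at one point. Thus $(L/\eta)\tilde y$ is bounded in $W^{1,p}$ and converges uniformly to a function $s$ with the stated equation. Independence of $a$ follows from \eqref{eq:yclose}, as the sets $N(\rho)$ are nested and map onto $T$.
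\end{proof}

\subsection{The neck equation}

It remains to identify the flux $c$. We first do so where the neck is open at the scale $\eta/L$.

\begin{prop}\label{prop:open}
We have $c=m$ almost everywhere on $\{s\ne0\}$.
\end{prop}
\begin{proof}
Let $\chi$ be supported in $\{s\ne0\}$. Over its support, $|y|$ is comparable to $\eta/L$ on $N(\rho)$, and so $|x_1|\gtrsim\eta/(L\rho)$. We compute
\[
I=\int_{N(\rho)}\chi\,\langle\nabla w,\nabla\log|x_1|\rangle
\]
in two ways.

First, we apply \eqref{eq:green} with $f=\log|x_1|$ and $\Lambda=O(L)$. On $Y_1$ we have $f=-aL$. On $Y_2$ we have
\[
f=\log|y|-\log\rho=-(1-a)L-\log L+\log|s|+o(1).
\]
The last three terms contribute $o(\eta)$. Indeed, $\rho\,\partial_rw=O(\eta)$ pointwise and $\int\chi q_2=O(\eta/L)$, while $q_2/\eta$ is bounded and tends weakly to zero. By Lemma \ref{lem:flux} i),
\begin{equation}\label{eq:I1}
I/2\pi\eta\longrightarrow(1-2a)\int_T\chi c .
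\end{equation}

Second, on a complex plane $\langle\nabla w,\nabla\log|x_1|\rangle\vol=\omega\wedge\dd w\wedge\dd\vartheta_1$. On $N$ this identity holds with an error $O((\Theta+\eta)|\nabla w|/|x_1|)$. By \eqref{eq:tube} the integral of the error is $O(\eta L\rho)$. So Stokes' theorem gives
\[
I=\int_{\partial N(\rho)}\chi w\,\omega\wedge\dd\vartheta_1-\int_{N(\rho)}w\,\dd\chi\wedge\omega\wedge\dd\vartheta_1+o(\eta).
\]
Where $|x_1|<|x_2|$ we write $\vartheta_1=\arg y-\vartheta_2$. This shows that $|\nabla\vartheta_1|\lesssim1/r+(L/\eta)|\nabla y|$ throughout. We have $r\ge|y|^{1/2}\ge\eta$, so a dyadic decomposition and \eqref{eq:tube} bound the second integral by $O(\eta L\rho)$.

On the boundary, $\omega=\dd A+O(\eta/\rho^2)$, and this error contributes $o(\eta)$. On $Y_2$ we have $\arg y=\arg s(z)+\psi$, with $\psi$ single-valued and $o(1)$. The term $\int_{Y_2}\chi w\,\dd A\wedge\dd\arg y$ is therefore $o(\eta)$, after integrating by parts in $\vartheta_2$. What remains is $2\pi\int_T\chi(\av w_1-\av w_2)$. By Lemma \ref{lem:flux} ii),
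\begin{equation}\label{eq:I2}
I/2\pi\eta\longrightarrow\int_T\chi(m-2ac).
\end{equation}
Comparing \eqref{eq:I1} and \eqref{eq:I2} gives $c=m$.
\end{proof}

For a general Cayley the neck could close over an open set, leaving the two sheets disconnected there. On a torus this is prevented by the topology.

\begin{prop}\label{prop:closed}
We have $c\ne0$ almost everywhere on $\{m\ne0\}$.
\end{prop}
\begin{proof}
Let $m_0=m(z_1)\ne0$ for some $z_1\in T$, and put
\[
f=\re\frac{w/\eta-\frac12(h_1+h_2)(z_1)}{m_0}.
\]
By Lemma \ref{lem:flux} iii) we can choose $a$ and a disc $D$ about $z_1$ so small that the following holds for large $n$. For $z\in3D$ and $\rho\le r\le2\rho$, we have $f>1/3$ on the first sheet and $f<-1/3$ on the second.

Let $G$ be a smooth non-decreasing function with $G=0$ on $(-\infty,-\frac13]$, $G=1$ on $[\frac13,\infty)$, and $G'\ge\frac12$ on $[-\frac14,\frac14]$. Applying \eqref{eq:green} to $G(f)$, we find for $\chi$ supported in $3D$ that
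\begin{equation}\label{eq:energy}
L\int_{N(\rho)}\chi\,G'(f)|\nabla f|^2\longrightarrow2\pi\int_T\chi\re(c/m_0).
\end{equation}
In particular $\re(c/m_0)\ge0$ on $3D$. We now bound the left-hand side from below.

Let $\chi_0$ be a cut-off function supported in $3D$ and equal to one on $2D$. Put $u=\chi_0(z)(1-4|f|)_+$ on $N(\rho)$. Extended by zero, this is a Lipschitz function on $N$. By \eqref{eq:tube}, $\int_N(u+|\nabla u|)\lesssim\rho$.

Fix a disc $D'\subset D$ of radius $t$. Choose an $\eta$-separated set of regular values $z^i\in D'$, with cardinality comparable to $t^2/\eta^2$. By Lemma \ref{lem:top} i), there are points $Q_i\in N(\rho)$ over $z^i$ with $f(Q_i)=0$. The ambient Lipschitz constant of $f$ is $O(1/\eta)$. Hence $u\ge\frac12$ on the intersection of $N$ with a ball about $Q_i$ of radius comparable to $\eta$. Let $k$ be the average over $i$ of the functions $\max(d(Q_i,\cdot),\eta)^{-3}$. Then \eqref{eq:vol} and \eqref{eq:riesz} give
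\[
1\lesssim o(1)+\int_N|\nabla u|\,k .
\]
Where $z\notin2D'$ we have $k\lesssim t^{-3}$, so this region contributes $o(1)$. Summing \eqref{eq:vol} over dyadic shells gives
\[
\int_N\max(d(Q_i,\cdot),\eta)^{-3}\max(d(Q_j,\cdot),\eta)^{-3}\lesssim\max(|z^i-z^j|,\eta)^{-2}.
\]
Averaging over $i$ and $j$, we get $\int_Nk^2\lesssim L/t^2$. By the Cauchy--Schwarz inequality, for large $n$,
\[
\frac{t^2}{L}\lesssim\int_{\{z\in2D'\}}|\nabla u|^2\lesssim\int_{N(\rho)\cap\{z\in2D'\}}G'(f)|\nabla f|^2 .
\]
Now \eqref{eq:energy} gives $\int_{3D'}\re(c/m_0)\gtrsim t^2$, with a constant independent of $D'$. By Lebesgue differentiation, $\re(c/m_0)>0$ almost everywhere on $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:neck}]
The derivative of a Sobolev function vanishes almost everywhere on its zero set. So Lemma \ref{lem:size} gives $c=0$ almost everywhere on $\{s=0\}$. By Proposition \ref{prop:closed}, $m=0$ almost everywhere on this set as well. Together with Proposition \ref{prop:open}, this shows that $c=m$ almost everywhere on $T$. Hence $\partial_{\bar z}s=\frac\kappa2\bar m$, and $s-\frac\kappa2s_0$ is constant. Part i) is now Lemma \ref{lem:size} with $a=1/10$. Part ii) follows from i) and Lemma \ref{lem:top} ii).
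\end{proof}

\section{Twisted connected sums}

We use the construction of Kovalev \cite{Kov03}, in the form given by Corti, Haskins, Nordstr\"om and Pacini \cite{CHNP}. Our task is to compute the leading deviation of the metric from a product in the neck.

Let $(X,\omega_1,\omega_2,\omega_3)$ be a hyperk\"ahler K3 surface with complex structures $I_1,I_2,I_3$. Let $T=\R^2/2\pi\Z^2$ have coordinates $\theta_1,\theta_2$. On $X\times T\times\R_t$ consider the $G_2$-structure
\[
\varphi_0=\dd\theta_1\wedge\omega_1+\dd\theta_2\wedge\omega_2+\dd t\wedge\omega_3-\dd\theta_1\wedge\dd\theta_2\wedge\dd t .
\]
It comes from a Calabi--Yau threefold in three ways:
\begin{align}
\varphi_0&=\dd\theta_1\wedge(\omega_1+\dd t\wedge\dd\theta_2)+\re\big((\dd\theta_2-i\,\dd t)\wedge(\omega_2+i\omega_3)\big)\label{eq:plus}\\
&=\dd\theta_2\wedge(\omega_2-\dd t\wedge\dd\theta_1)+\re\big((\dd\theta_1+i\,\dd t)\wedge(\omega_1-i\omega_3)\big)\label{eq:minus}\\
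&=\dd t\wedge(\omega_3-\dd\theta_1\wedge\dd\theta_2)+\re\big((\dd\theta_1-i\,\dd\theta_2)\wedge(\omega_1+i\omega_2)\big).\label{eq:third}
\end{align}
The first two describe the ends of the building blocks. Suppose that $(X,I_3)$ is elliptic, and add a real coordinate $v$. Then \eqref{eq:third} identifies $\dd v\wedge\varphi_0+\star\varphi_0$ with the form $\Phi_0$ of Section \ref{sec:model}, where $z=\theta_1-i\theta_2$ and $w=v+it$.

\subsection{Asymptotics of the building blocks}

\begin{prop}\label{prop:acyl}
Let $\bar Z\to\PP^1$ be a fibred projective threefold whose fibre over $0$ is a smooth anticanonical K3 surface $X$. Let $(\omega_X,\Omega_X)$ be a Calabi--Yau structure on $X$, with $[\omega_X]$ the restriction of a K\"ahler class of $\bar Z$. Suppose that the first non-zero eigenvalue of the Laplacian of $X$ is at least $4$. Then $Z=\bar Z\setminus X$ has a Calabi--Yau structure which on the end $X\times S^1\times(t_0,\infty)$ satisfies, with all derivatives,
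\[
\omega=\omega_X+\dd t\wedge\dd\theta+O(e^{-3t/2}),\qquad
\Omega=(\dd\theta-i\,\dd t)\wedge(\Omega_X+\zeta A)+O(e^{-3t/2}).
\]
Here $\zeta=e^{-t-i\theta}$ is a coordinate on $\PP^1$, and $A$ is the complex anti-self-dual harmonic form representing the derivative at $\zeta=0$ of the periods of the fibres.
\end{prop}
\begin{proof}
Let $\Omega=i\zeta^{-1}\dd\zeta\wedge\Omega_\zeta$ be the meromorphic volume form with $\Omega_0=\Omega_X$. Replacing $\zeta$ by $\zeta+b\zeta^2$ for a suitable $b$, we arrange that $\int\Omega_\zeta\wedge\bar\Omega_\zeta$ is constant up to $O(|\zeta|^2)$.

Let $\bar\omega$ be a K\"ahler form in the given class. By Yau's theorem there is a smooth function $\varrho$ near $X$ such that $\omega_{SF}=\bar\omega+i\partial\bar\partial\varrho$ is Ricci-flat on each fibre. Cut off $\varrho$ by a function of $\zeta$, which preserves positivity along the fibres. Then add the pull-back of an area form on $\PP^1\setminus\{0\}$ which is large on a compact set and equals $\dd t\wedge\dd\theta$ for large $t$. This gives an asymptotically cylindrical K\"ahler form $\omega'$ on $Z$. The Calabi--Yau volume form of $\Omega$ is that of $\omega'$ times $e^f$, where $f=O(e^{-2t})$. By adding or removing area far along the end, we arrange that $\int_Z(e^f-1)\omega'^3=0$.

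Under these hypotheses, \cite[Thm.~4.1]{HHN} provides a function $u$, decaying exponentially with all derivatives, such that $\omega=\omega'+i\partial\bar\partial u$ is K\"ahler and $\omega^3=e^f\omega'^3$. On the end, the cylindrical Laplacian of $u$ is a sum of terms which are $O(e^{-2t})$, quadratic in $u$, or linear in $u$ with coefficients $O(e^{-t})$. By the eigenvalue assumption, the only harmonic functions on the cylinder with a decay rate in $(0,2)$ are the $\re(b\zeta)$. Iterating the weighted estimates of \cite{LM} gives $u=\re(b\zeta)+O(e^{-3t/2})$. The first term is pluriharmonic, so $\omega=\omega'+O(e^{-3t/2})$.

Trivialise the fibration near $X$ by $\omega_{SF}$-parallel transport along rays. Then $\omega_{SF}$ restricts to $\omega_X$ on each fibre, and its mixed components vanish along $X$. So $\omega_{SF}=\omega_X+O(e^{-2t})$ in the cylindrical metric. The horizontal spaces along $X$ are complex lines. Hence
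\[
\Omega=i\zeta^{-1}\dd\zeta\wedge(\Omega_X+\zeta A+\bar\zeta A')+O(e^{-2t})
\]
for two-forms $A,A'$ on $X$. From $\dd\Omega=0$ we get $A'=0$ and $\dd A=0$. On the fibres we have $\Omega_\zeta^2=0$, $\Omega_\zeta\wedge\omega_X=0$ and $\Omega_\zeta\wedge\bar\Omega_\zeta=(2+O(|\zeta|^2))\omega_X^2$. Differentiating at $\zeta=0$ shows that $A$ is anti-self-dual.
\end{proof}

\subsection{The matching K3 surface}

Let $C$ be a fibre of type $I_1$ on $(X,I_3)$. Let $\xi$ be a coordinate on $\tilde C$ with $\xi(p_1)=0$ and $\xi(p_2)=\infty$. For a complex anti-self-dual harmonic form $A$ we define
\[
\mathcal R(A)=\int_{\tilde C}\log|\xi|\,\Big(A-\frac{\int_CA}{\int_C\omega_3}\,\omega_3\Big).
\]
This is the real regulator of the nodal curve, studied on K3 surfaces by Chen and Lewis \cite{CL}. We need only the following elementary case.

\begin{lem}\label{lem:reg}
Suppose that two sections of the fibration meet $C$ at points $P,Q$ with $|\xi(P)|\ne|\xi(Q)|$. Then $\mathcal R\ne0$.
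\end{lem}
\begin{proof}
Let $\alpha$ be the harmonic form dual to the difference of the sections, and $A$ its anti-self-dual part. Then $\alpha$ has type $(1,1)$ and $\int_C\alpha=0$, so $\mathcal R(A)=\int_{\tilde C}\log|\xi|\,\alpha$. By the Poincar\'e--Lelong formula, $\alpha$ differs from the current of the two sections by $i\partial\bar\partial u$, with $u$ smooth away from them. Sections avoid the node, so $u(p_1)=u(p_2)$. Integrating by parts gives $\mathcal R(A)=\log|\xi(P)|-\log|\xi(Q)|$.
\end{proof}

\begin{prop}\label{prop:K3}
There is a hyperk\"ahler K3 surface $X$ such that:
\begin{itemize}
\item[i)] For $j=1,2$, the class $e_j=[\omega_j]$ is integral, has square $8$, and generates the Picard group of $(X,I_j)$.
\item[ii)] $(X,I_3)$ has an elliptic fibration with a fibre of type $I_1$ for which $\mathcal R\ne0$.
\end{itemize}
\end{prop}
\begin{proof}
Let $(X,I_3)$ be the Kummer surface of $\C/(\Z+i\Z)\times\C/(\Z+2i\Z)$. In lattice coordinates the holomorphic two-form of this product is
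\[
(\dd t_{13}-2\dd t_{24})+i(2\dd t_{14}+\dd t_{23}).
\]
Its transcendental lattice is therefore $\langle4\rangle\oplus\langle4\rangle$, and that of $X$ is $\langle8\rangle\oplus\langle8\rangle$ \cite[Prop.~4.3]{Mor}. Choose an orthogonal basis $e_1,e_2$ of the latter such that $e_1+ie_2$ is the class of a holomorphic form $\omega_1+i\omega_2$. Let $\omega_3$ be a Ricci-flat K\"ahler form whose class has square $8$ and is orthogonal to no non-zero element of $\mathrm{Pic}(X,I_3)$. The integral classes orthogonal to $\omega_2$ and $\omega_3$ are then the multiples of $e_1$. The same holds with $1$ and $2$ exchanged, which proves i).

For ii), write the two elliptic curves as double covers branched at infinity and at the roots of $f(a)=a^3-a$ and of a real cubic $g(b)$ with three real roots. Then $X$ is birational to the pencil of plane cubics
\[
f(a)=\tau^2g(b),
\]
known as Inose's pencil, and $\tau$ defines an elliptic fibration. The two critical values of $f$ are opposite. Those of $g$ have opposite signs and different absolute values, since otherwise the second curve would have $j$-invariant $1728$. Pick critical points $a_0,b_0$ and let $\tau^2=f(a_0)/g(b_0)$. The corresponding cubic $C$ has exactly one singular point, the node $(a_0,b_0)$, so it is irreducible. The total space is smooth there, and $C$ is a fibre of type $I_1$.

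We have $ff''<0$ at $a_0$ and $gg''<0$ at $b_0$. Hence $f''(a_0)$ and $\tau^2g''(b_0)$ have the same sign, and the two branches at the node are real. So $\xi$ can be chosen real on the real points of $C$. The pairs of roots of $f$ and $g$ define nine sections, which meet $C$ in distinct real points. Their nine values of $\xi$ cannot all have the same absolute value, and Lemma \ref{lem:reg} applies.
\end{proof}

By i) and \cite{SD}, $(X,I_1)$ is a complete intersection $Q_1=Q_2=Q_3=0$ of quadrics in $\PP^5$. For a general basis of this net, $\{Q_1=Q_2=0\}$ is a smooth Fano threefold. For a general quadric $Q$, the anticanonical pencil $Q_3+\zeta Q$ on it has a smooth base curve. Let $\bar Z_+$ be the blow-up of this curve. It is fibred with anticanonical fibre $X$, and its K\"ahler classes restrict to the positive multiples of $e_1$.

Let $A_+$ be the form given by Proposition \ref{prop:acyl}. It depends linearly on the first order deformation $(Q_1,Q_2,Q_3)\mapsto(0,0,Q)$, which is a rank one linear map from the net to the space of quadrics. Rank one maps span all such maps. Every small polarised deformation of $X$ is again an intersection of three quadrics, so by the local Torelli theorem the forms $A_+$ span all complex anti-self-dual harmonic forms. For general choices we thus have $\mathcal R(A_+)\ne0$. In the same way we construct $\bar Z_-$ from $(X,I_2)$, with $\mathcal R(A_-)\ne0$.

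Finally we replace each $\omega_j$ by $\epsilon^2\omega_j$, and so $A_\pm$ by $\epsilon^2A_\pm$, keeping the same notation. Here $\epsilon>0$ is small and will be fixed in Lemma \ref{lem:nondeg}. For small $\epsilon$ the eigenvalue condition of Proposition \ref{prop:acyl} holds.

\subsection{The first order term in the neck}

We use Joyce's existence theorem \cite[Thm.~11.6.1]{Joy00}, rescaled to unit length. Let $\varphi'$ be a closed $G_2$-structure on a compact manifold, with given bounds on curvature and injectivity radius. Let $\psi'$ be a closed four-form, and put $E=\star\varphi'-\psi'$. The theorem states that if
\[
e=\|E\|_{L^2}+\|E\|_{C^0}+\|\dd E\|_{L^{14}}
\]
is small, then there is a torsion-free $\varphi$, cohomologous to $\varphi'$, with $\|\varphi-\varphi'\|_{C^0}\lesssim e$. The constants depend only on the given bounds. In its proof, $\varsigma=\varphi-\varphi'$ solves the elliptic system
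\[
\dd\varsigma=0,\qquad\dd^*\varsigma=\star\,\dd(\pm E+\mathcal Q),
\]
where $\mathcal Q$ is a smooth pointwise function of $(\varsigma,E)$ vanishing to second order. If all derivatives of $\varphi'$ are bounded, interior estimates therefore give $\|\varsigma\|_{C^k}\lesssim e+\|E\|_{C^{k+1}}$.

Glue $Z_+\times S^1$ to $Z_-\times S^1$ using \eqref{eq:plus} and \eqref{eq:minus}, with cylindrical coordinates $t_\pm=\ell\pm t$. The result $M$ is simply connected \cite[Thm.~4.8]{CHNP}, so every torsion-free $G_2$-structure on it has holonomy $G_2$. Put $\eta=e^{-\ell}$.

\begin{prop}\label{prop:glue}
For large $\ell$ there is a torsion-free $G_2$-structure $\varphi_\ell$ on $M$, cohomologous to $\varphi_0$ on the neck, such that $(\varphi_\ell-\varphi_0)/\eta$ converges on $X\times T\times\R$ to
\[
\dot\varphi=\re\big(e^{-t-i\theta_2}(\dd\theta_2-i\,\dd t)\wedge A_+\big)+\re\big(e^{t-i\theta_1}(\dd\theta_1+i\,\dd t)\wedge A_-\big).
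\]
\end{prop}
\begin{proof}
On the neck $|t|\le\ell-t_0$, the structures of the two halves are $\varphi_0+\dd\lambda_\pm$, with dual forms $\star\varphi_0+\dd\mu_\pm$. Here $\lambda_\pm$ and $\mu_\pm$ are $O(e^{-t_\pm})$ and are obtained by integrating from infinity. We keep both tails along the whole neck, setting
\[
\varphi'=\varphi_0+\dd(\chi_+\lambda_+)+\dd(\chi_-\lambda_-),\qquad\psi'=\star\varphi_0+\dd(\chi_+\mu_+)+\dd(\chi_-\mu_-).
\]
The function $\chi_\pm$ equals one, except that it is cut off over a unit interval at the end of the neck opposite to $Z_\pm$. These forms extend to closed forms on $M$.

The cut-off terms are $O(e^{-2\ell})$. Elsewhere $E$ is bounded by the product of the two tails, which is $O(e^{-t_+-t_-})=O(e^{-2\ell})$. The same bounds hold for derivatives. Hence $e\lesssim\sqrt\ell\,e^{-2\ell}$, and $\varphi_\ell-\varphi'=o(\eta)$ in every $C^k$. By Proposition \ref{prop:acyl}, $\varphi'=\varphi_0+\eta\dot\varphi+O(\eta^{3/2})$ on compact sets.
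\end{proof}

\begin{lem}\label{lem:nondeg}
For sufficiently small $\epsilon$, the map $s_0$ associated to $\dot\varphi$ has invertible derivative on a dense open subset of $T$.
\end{lem}
\begin{proof}
We have $\dot\varphi=\dd\theta_1\wedge\dot\omega_1+\dd\theta_2\wedge\dot\omega_2+\dd t\wedge\dot\omega_3$, with each $\dot\omega_j$ anti-self-dual on $X$, and
\[
\dot\omega_3=\im(e^{-t-i\theta_2}A_+)-\im(e^{t-i\theta_1}A_-).
\]
To first order the triple on each copy of $X$ remains orthonormal, and only the metric on $X$ varies, by $\dot g$ say. Thus $B=\frac i2\partial_t\dot g$. Since $\omega_3$ calibrates $C$, the first variations of $\omega_3|_C$ and of the area form agree. That is, $\frac12\tr_C\dot g=\dot\omega_3|_C/\omega_3|_C$.

Put $a_\pm=A_\pm|_{\tilde C}/\omega_3|_{\tilde C}$, which does not depend on $\epsilon$. At $t=0$ we get $\tr_SB=-i\im(e^{-i\theta_2}a_++e^{-i\theta_1}a_-)$. Hence
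\[
h=i\im\big(e^{-i\theta_2}H_++e^{-i\theta_1}H_-\big),\qquad(1-\epsilon^{-2}\Delta_1)H_\pm=a_\pm,
\]
where $\Delta_1$ is the Laplacian of $\tilde C$ for $\epsilon=1$.

Let $a_\pm^0$ be the mean of $a_\pm$. Then $H_\pm=a_\pm^0+\epsilon^2H_\pm'+O(\epsilon^4)$ with $\Delta_1H_\pm'=a_\pm^0-a_\pm$. As $\Delta_1\log|\xi|=2\pi(\delta_{p_1}-\delta_{p_2})$, we obtain
\[
b_\pm:=H_\pm(p_1)-H_\pm(p_2)=-\frac{\epsilon^2}{2\pi}\mathcal R_\pm+O(\epsilon^4),
\]
where $\mathcal R_\pm\ne0$ is the value of $\mathcal R(A_\pm)$ for $\epsilon=1$. We fix $\epsilon$ so small that $b_\pm\ne0$. Then
\begin{equation}\label{eq:s0}
\begin{aligned}
m&=i\im(b_+e^{-i\theta_2})+i\im(b_-e^{-i\theta_1}),\\
s_0&=2\re(b_+e^{-i\theta_2})-2i\re(b_-e^{-i\theta_1}),
\end{aligned}
\end{equation}
as one checks using $\partial_{\bar z}=\frac12(\partial_{\theta_1}-i\partial_{\theta_2})$. The Jacobian of $s_0$ is $\pm4\im(b_+e^{-i\theta_2})\im(b_-e^{-i\theta_1})$.
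\end{proof}

\subsection{Tori in the compact manifold}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For i), the form $\varphi_\ell$ is exact on each smooth fibre $N$. The linearisation of the coassociative condition is $\dd:\Omega^2_+(N)\to\dd\Omega^2(N)$, which is surjective \cite{McL}. Its kernel has dimension $b^2_+(T^4)=3$, so it consists of the normal fields of the fibration. The implicit function theorem deforms any compact family of smooth fibres to a $C^1$-close family. Its members are still disjoint.

For ii), fix $z_0$ as in Lemma \ref{lem:nondeg}. We claim that for some $c>0$ and all large $\ell$, the slice $v=0$ of $U(e^{-\ell},c)$ has the required property, for $\varphi_\ell$ and for all nearby structures. If not, there are $\ell_n\to\infty$, $c_n\to0$, torsion-free structures $\varphi_n$ within $e^{-2\ell_n}$ of $\varphi_{\ell_n}$ in $C^n$, and $\varphi_n$-coassociative tori $N_n$ of class $F$ meeting $U(e^{-\ell_n},c_n)$.

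The $N_n$ are connected and have bounded volume. By \eqref{eq:vol} they lie in a fixed compact part of the neck. We check that they have class $F$ there. Write the class of $N_n$ in $H_4(X\times T;\Z)$ as $k[X]+\beta\times[T]$.

Since $\varphi_n$ vanishes on $N_n$, we have $\int_{N_n}\dd\theta_j\wedge\varphi_0\to0$ for $j=1,2$. These integrals are fixed non-zero multiples of the integers $\beta\cdot e_2$ and $\beta\cdot e_1$, which therefore vanish for large $n$. We also have $[C]\cdot e_1=[C]\cdot e_2=0$.

Now let $\gamma\in H^2(X;\R)$ be orthogonal to $e_1$ and $e_2$. The group $H^2(Z_+;\R)$ is generated by the hyperplane class and the exceptional divisor, so its image in $H^2(X;\R)$ is $\R e_1$. By Poincar\'e--Lefschetz duality, $\gamma\wedge\dd\theta_2$ extends to a class on $Z_+$. Likewise $\gamma\wedge\dd\theta_1$ extends to $Z_-$. By Mayer--Vietoris, $\gamma\wedge\dd\theta_1\wedge\dd\theta_2$ extends to $M$, and so $\gamma\cdot\beta=\gamma\cdot[C]$. Hence $\beta=[C]$. Finally $k=0$, because $\int_X\star\varphi_n>0$ shows that $[X]\ne0$ in $H_4(M;\R)$.

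The forms $\dd v\wedge\varphi_n+\star\varphi_n$ are a perturbation in the sense of Definition \ref{dfn:split}, with first order term given by $\dot\varphi$. The tori $N_n\times\{0\}$ are Cayley, so Theorem \ref{thm:neck} applies. It gives $s(z_0)=0$ and winding number zero around $z_0$, which contradicts Lemma \ref{lem:nondeg}.

Lastly, let $N\subset M\times S^1$ be a Cayley torus of class $F$ for a product structure. Then $\int_N\dd v\wedge\varphi=0$, so $N$ is calibrated by $\star\varphi$. It is therefore a coassociative in a slice $M\times\{v\}$, and the result for $M$ applies.
\end{proof}

\begin{rem}
By \eqref{eq:s0} the image of $s_0$ is a rectangle. Theorem \ref{thm:neck} thus shows that each point of the expected discriminant near $t=0$ is replaced by a rectangle of forbidden parameters, with sides comparable to $e^{-\ell}/\ell$. Both building blocks are needed for this. If $A_-=0$, the rectangle degenerates to a segment. The tori are then products of a circle and a special Lagrangian in $Z_+$, and a segment is what Joyce's picture \cite{Joy03} predicts.
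\end{rem}

\begin{rem}\label{rem:collapse}
The numbers $b_\pm$ are real analytic in $\epsilon\in(0,\infty)$, and Lemma \ref{lem:reg} holds for every K\"ahler class $[\omega_3]$. Hence $\dot\varphi$ satisfies the non-degeneracy condition of Theorem \ref{thm:A} for all $\epsilon$ outside a discrete set, including cases where the fibres are arbitrarily small compared with $X$. We needed $\epsilon$ to be small in Proposition \ref{prop:acyl}, so that $\dot\varphi$ is the leading term in the neck. For large $\epsilon$ there are $T$-invariant terms which may decay more slowly. We expect them not to affect the conclusion, but we have not proved this.
\end{rem}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{CHNP15}

\bibitem[Ach98]{Ach}
B.~S. Acharya. On mirror symmetry for manifolds of exceptional holonomy. \emph{Nuclear Physics B}, 524:269--282, 1998.

\bibitem[Bar10]{Bar}
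D.~Baraglia. Moduli of coassociative submanifolds and semi-flat $G_2$-manifolds. \emph{Journal of Geometry and Physics}, 60:1903--1918, 2010.

\bibitem[BDZ17]{BDZ}
A.~P. Braun and M.~Del Zotto. Mirror symmetry for $G_2$-manifolds: twisted connected sums and dual tops. arXiv:1701.05202. See also arXiv:1712.06571.

\bibitem[CL05]{CL}
X.~Chen and J.~D. Lewis. The Hodge-$\mathcal D$-conjecture for K3 and abelian surfaces. \emph{Journal of Algebraic Geometry}, 14:213--240, 2005.

\bibitem[CHNP15]{CHNP}
A.~Corti, M.~Haskins, J.~Nordstr\"om and T.~Pacini. $G_2$-manifolds and associative submanifolds via semi-Fano 3-folds. \emph{Duke Mathematical Journal}, 164:1971--2092, 2015.

\bibitem[Eng23]{EngI}
G.~Englebert. Conically singular Cayley submanifolds I: Deformations. arXiv preprint, 2023.

\bibitem[Eng24]{EngIII}
G.~Englebert. Conically singular Cayley submanifolds III: Fibrations. arXiv:2407.20415.

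\bibitem[GYZ03]{GYZ}
S.~Gukov, S.-T. Yau and E.~Zaslow. Duality and fibrations on $G_2$ manifolds. \emph{Turkish Journal of Mathematics}, 27:61--97, 2003.

\bibitem[HL82]{HL}
R.~Harvey and H.~B. Lawson. Calibrated geometries. \emph{Acta Mathematica}, 148:47--157, 1982.

\bibitem[HHN15]{HHN}
M.~Haskins, H.-J. Hein and J.~Nordstr\"om. Asymptotically cylindrical Calabi--Yau manifolds. \emph{Journal of Differential Geometry}, 101:213--265, 2015.

\bibitem[Joy00]{Joy00}
D.~D. Joyce. \emph{Compact Manifolds with Special Holonomy}. Oxford University Press, 2000.

\bibitem[Joy03]{Joy03}
D.~D. Joyce. Singularities of special Lagrangian fibrations and the SYZ conjecture. \emph{Communications in Analysis and Geometry}, 11:859--907, 2003.

\bibitem[KY10]{KY}
N.~Kapouleas and S.-D. Yang. Minimal surfaces in the three-sphere by doubling the Clifford torus. \emph{American Journal of Mathematics}, 132:257--295, 2010.

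\bibitem[Kin71]{King}
J.~R. King. The currents defined by analytic varieties. \emph{Acta Mathematica}, 127:185--220, 1971.

\bibitem[Kov03]{Kov03}
A.~Kovalev. Twisted connected sums and special Riemannian holonomy. \emph{Journal f\"ur die reine und angewandte Mathematik}, 565:125--160, 2003.

\bibitem[Kov05]{Kov05}
A.~Kovalev. Coassociative K3 fibrations of compact $G_2$-manifolds. arXiv preprint, 2005.

\bibitem[LL09]{LL}
J.-H. Lee and N.~C. Leung. Geometric structures on $G_2$ and $\Spin(7)$-manifolds. \emph{Advances in Theoretical and Mathematical Physics}, 13:1--31, 2009.

\bibitem[Li22]{Li}
Y.~Li. Strominger--Yau--Zaslow conjecture for Calabi--Yau hypersurfaces in the Fermat family. \emph{Acta Mathematica}, 229:1--53, 2022.

\bibitem[LMR26]{LMR}
J.~Lin, V.~F. Majewski and J.~Rzemieniecki. Non-existence of smooth full-holonomy Cayley fibrations. arXiv:2603.26920.

\bibitem[LM85]{LM}
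R.~B. Lockhart and R.~C. McOwen. Elliptic differential operators on noncompact manifolds. \emph{Annali della Scuola Normale Superiore di Pisa}, 12:409--447, 1985.

\bibitem[McL98]{McL}
R.~C. McLean. Deformations of calibrated submanifolds. \emph{Communications in Analysis and Geometry}, 6:705--747, 1998.

\bibitem[Mor84]{Mor}
D.~R. Morrison. On K3 surfaces with large Picard number. \emph{Inventiones mathematicae}, 75:105--121, 1984.

\bibitem[SD74]{SD}
B.~Saint-Donat. Projective models of K3 surfaces. \emph{American Journal of Mathematics}, 96:602--639, 1974.

\bibitem[Sim83]{Sim}
L.~Simon. \emph{Lectures on Geometric Measure Theory}. Australian National University, 1983.

\bibitem[SYZ96]{SYZ}
A.~Strominger, S.-T. Yau and E.~Zaslow. Mirror symmetry is $T$-duality. \emph{Nuclear Physics B}, 479:243--259, 1996.

\end{thebibliography}

\end{document}
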